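\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\e{\varepsilon}
\def\k{\kappa}
\def\la{\lambda}
\def\La{\Lambda}
\def\ga{\gamma}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf First return probabilities and mixing\\ for the periodic Lorentz gas with a hole}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip6mm\noindent
{\it running head}: first returns of the Lorentz gas

\vskip2mm\noindent
{\it key words}: periodic Lorentz gas; infinite horizon; first return time; open system; regeneration

\begin{abstract}
Consider the periodic Lorentz gas in a tube or in the plane, with finite or infinite horizon, and a bounded set $H$ of collisions with positive measure and piecewise smooth boundary. We prove that the measure of the points of $H$ whose first return to $H$ takes exactly $n$ collisions is asymptotic to a constant multiple of $n^{-3/2}$, $n^{-3/2}\sqrt{\log n}$, $1/(n\log^2n)$ or $1/(n\log n\,(\log\log n)^2)$ in the four respective models. The constant is explicit and independent of $H$. Earlier results gave the tail of the return time to a whole cell. The formula follows from a mixing theorem for the gas killed on $H$, which requires no smallness or Markov property of the hole.
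\end{abstract}

\section{Introduction and main results}

Take finitely many disjoint closed convex scatterers in the two-dimensional torus, with $C^3$ boundaries of positive curvature. Lift them to the tube $\R\times(\R/\Z)$ (the case $d=1$) or to the plane (the case $d=2$). Let $T:M\to M$ be the collision map of a point particle reflected elastically by the lifted scatterers. It is a $\Z^d$-extension of the Sinai billiard map $(\bar M,\bar T,\bar\mu)$:
$$M=\bar M\times\Z^d,\qquad T(p,\ell)=(\bar Tp,\ell+\k(p)).$$
It preserves the product $\mu$ of the Liouville probability $\bar\mu$ and counting measure. The set $\bar M\times\{\ell\}$ is the {\it cell} $\ell$, and $\one_\ell$ is its indicator. For $H\subset M$ put $\varphi_H(\xi)=\inf\{n\ge1:T^n\xi\in H\}$. We study, for large $n$, the correlations of the gas killed on $H$,
$$C^n_H(f,g)=\int_{\{\varphi_H\ge n\}}f\cdot g\circ T^n\,d\mu,$$
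and in particular the law of the first return, $C^n_H(1_H,1_H)=\mu(H\cap\{\varphi_H=n\})$.

For random walks the corresponding results are classical. Kesten \cite{K} showed that the killed transition probability, divided by the first return probability, converges to an expression in harmonic functions. See also Jain and Pruitt \cite{JP} for the first return probability in the plane, and Uchiyama \cite{U} for a planar formula that is uniform in the end points.

For the Lorentz gas, local limit theorems without killing were proved by Sz\'asz and Varj\'u \cite{SV1,SV2}, and mixing rates by P\`ene \cite{P}. When $H$ is a cell, the tail $\mu(H\cap\{\varphi_H>n\})$ was found by Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} for the plane with finite horizon, and by P\`ene and Terhesiu \cite{PT} for infinite horizon. Dolgopyat and N\'andori \cite{DN} treat survival, and the position of the surviving particle, in a finite horizon tube with absorbing ends. These tail formulas do not give the individual terms, for which no monotonicity is available. Local information on return times is needed in operator renewal theory, and Terhesiu \cite{T} obtained a smooth tail estimate for this purpose for $\Z$-extensions of Gibbs--Markov semiflows. To our knowledge the asymptotic form of $\mu(H\cap\{\varphi_H=n\})$ has remained open for every periodic Lorentz gas, even when $H$ is a cell. Here we determine it, together with that of $C^n_H$. (On a compact table with a small hole the escape is exponentially fast and the problem is of a different kind; see \cite{DWY}.)

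We assume throughout that one of the following holds. Either the free flight is bounded ({\it finite horizon}), or the corridors, that is, the open strips free of scatterers, have directions whose projections span $\R^d$ ({\it infinite horizon}). For $t\ge16$ put
$$
(V(t),W(t))=\begin{cases}(1,\ \log t)&\mbox{for finite horizon},\\
(\log t,\ \log\log t)&\mbox{for infinite horizon},\end{cases}
\qquad b_t=\sqrt{tV(t)}.
$$
With $\k_n=\sum_{k<n}\k\circ\bar T^k$, it is known \cite{BS,Y,SV2} that
\begin{equation}\label{clt}
\bar\mu(|\k|>t)=O(t^{-2})\qquad\mbox{and}\qquad \k_n/b_n\Longrightarrow N(0,\Sigma)
\end{equation}
for a positive definite matrix $\Sigma$, which is a number if $d=1$. Define
\begin{align*}
\ga_n&=\sqrt{\frac{\Sigma V(n)}{2\pi}}\;n^{-3/2},&
a_\infty(\ell)&=\frac{|\ell|}{\Sigma V(|\ell|^2)}&&(d=1),\\
\ga_n&=\frac{2\pi\sqrt{\det\Sigma}}{nV(n)W(n)^2},&
a_\infty(\ell)&=\frac{W(|\ell|^2)}{2\pi\sqrt{\det\Sigma}}&&(d=2).
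\end{align*}

Call a bounded measurable $f:M\to\R$ {\it regular} if it vanishes outside finitely many cells and $\int{\rm osc}_\e f\,d\mu=O(\e^\eta)$ as $\e\to0$ for some $\eta>0$. Here ${\rm osc}_\e f(\xi)$ is the oscillation of $f$ on the $\e$-ball about $\xi$. A {\it hole} is a set $H$ such that $\mu(H)>0$ and $1_H$ is regular. Examples are a cell, a finite union of scatterers or of arcs on them, and any bounded region of $M$ with piecewise $C^1$ boundary. Let $\iota$ be the time reversal, which changes the sign of the collision angle. It preserves $\mu$ and each cell, and $\iota T\iota=T^{-1}$. Write $\check f=f\circ\iota$ and $\check H=\iota H$.

\begin{thm}\label{thm1}
To each hole $H$ there correspond linear functionals $\nu_H$ and $\nu'_H$ on the regular functions such that, for all regular $f$ and $g$, as $n\to\infty$
\begin{equation}\label{main}
C^n_H(f,g)=\ga_n\Big[\nu_H(f)\,\nu_{\check H}(\check g)+\nu'_H(f)\,\nu'_{\check H}(\check g)+o(1)\Big].
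\end{equation}
The functional $\nu_H$ is positive and satisfies
\begin{equation}\label{growth}
\nu_H(1_H)=1,\qquad \nu_H(\one_\ell)\sim a_\infty(\ell)\quad(|\ell|\to\infty).
\end{equation}
For the tube with finite horizon, $\nu'_H(1_H)=0$ and $\nu'_H(\one_\ell)\sim\ell/\Sigma$. In the other three models $\nu'_H=0$.
\end{thm}

\noindent{\sc Remark 1.}
(a) If $H$ shuts off the support of $f$ from infinity, the limit in (\ref{main}) may vanish. By (\ref{growth}), $\nu_H(\one_\ell)>0$ for all but finitely many cells.

(b) Time is counted in collisions. We do not treat the flow, nor planar tables all of whose corridors are parallel.

\vskip2mm
The choice $g=1_H$ gives the local laws of the return and hitting times.

\begin{cor}\label{cor1}
For every hole $H$ and every regular $f$, as $n\to\infty$
$$\mu(H\cap\{\varphi_H=n\})\sim\ga_n\qquad\mbox{and}\qquad
\int_{\{\varphi_H=n\}}f\,d\mu=\ga_n\big(\nu_H(f)+o(1)\big).$$
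\end{cor}

Summation gives the tails $\sqrt{2\Sigma V(n)/(\pi n)}$ for $d=1$ and $2\pi\sqrt{\det\Sigma}/W(n)$ for $d=2$. Thus the tail formulas of \cite{DSV,PT} are recovered and extended to all holes.

The product form of (\ref{main}) comes from the fact that a long surviving trajectory approaches the hole only near its two ends. Let $M(\rho)$ be the union of the cells $\ell$ with $|\ell|\le\rho$.

\begin{prop}\label{prop1}
For every hole $H$ and every $\rho$,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\frac1{\ga_n}\,
\mu\Big(\{\varphi_H\ge n\}\cap M(\rho)\cap T^{-n}M(\rho)\cap\!\!\bigcup_{K<k<n-K}\!\!T^{-k}M(\rho)\Big)=0.$$
\end{prop}

The splitting of a killed path into two ends and a long middle part is used for random walks in \cite{K,U}. To carry it out for billiards, we cut the trajectory into independent cycles, in such a way that each cut made in one chosen cell falls inside $H$. Killing at those cuts alone is a scalar renewal problem, which we solve by singularity analysis. The rest of $H$ then acts only on the ends of the trajectory and can be absorbed into $f$ and $g$.

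In Section 2 we construct the cycles, solve the renewal problem and prove Proposition \ref{prop1}. Theorem \ref{thm1} is proved in Section 3. After a translation we may assume that $H$ has an interior point in the cell $0$, since $\mu(\partial H)=0<\mu(H)$. We write $\br x=1+|x|$ for $x\in\Z^d$.

\section{Renewal estimates and proof of Proposition \ref{prop1}}

\subsection{Preliminary results}

We use the following properties of the towers of Young \cite{Y} and Chernov \cite{C}. The statements about $\k$ and the spectral property (T3) are from \cite{SV1,SV2}; see also the accounts in \cite{P,PT}.

\begin{itemize}
\item[(T1)] There is an ergodic, measure preserving, full-branch Gibbs--Markov map $F$ of a probability space $(Y,m_Y)$, with countable partition $\mathcal J$. The Jacobians $D_j$ of its inverse branches $F_j^{-1}$ satisfy $|\log D_j|_\vartheta\le C_0$. Here $0<\vartheta<1$, and $|\cdot|_\vartheta$ is the Lipschitz constant for the metric $\vartheta^{\,\rm separation\ time}$. There is also a roof function $R:\mathcal J\to\mathbb N$ with an exponential moment. The tower over $F$ with roof $R$ generates a stationary sequence $(\zeta_k)_{k\in\Z}$ of {\it symbols} $(j,l)$, where $j\in\mathcal J$ and $0\le l<R(j)$.

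\item[(T2)] The sequence $(\zeta_k)$ determines a point $p\in\bar M$ with law $\bar\mu$, and the shifted sequence determines $\bar Tp$. The value $\k(p)$ depends only on $\zeta_0$. Sequences that agree on $[-k,k]$ give points at distance at most $C\vartheta^k$.

\item[(T3)] Let $\mathcal P$ be the transfer operator of the tower, and let $v$ belong to Young's Banach space of functions on it. Then, in $L^1$, $\mathcal P^nv\to\int v$, and $\mathcal P^n(e^{i\theta\cdot\k_n}v)\to0$ for $\theta\notin2\pi\Z^d$.
\end{itemize}

Property (T3) is needed only for the consequence that
\begin{equation}\label{aper}
\mbox{the vectors $(R,\k_R)(j)$, $j\in\mathcal J$, generate the group $\Z^{1+d}$.}
\end{equation}
Otherwise some $(t,\theta)\notin2\pi\Z^{1+d}$ would satisfy $e^{i(tR+\theta\cdot\k_R)}\equiv1$. The bounded, piecewise constant function $v(y,l)=e^{i(tl+\theta\cdot\k_l(y))}$ would then solve $\mathcal P(e^{i\theta\cdot\k}v)=e^{-it}v$, contrary to (T3).

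The next lemma is a case of the transfer theorems of Flajolet and Odlyzko \cite{FO}, applied to the derivative $g'$. For $r>1$ let
$$\Delta_r=\{z:|z|<r,\ z\ne1,\ |\arg(z-1)|>\pi/4\}.$$
Put $\mathcal L(t)=t^{2-d/2}\ga_t$ for $t\ge16$ and $\mathcal L(t)=\mathcal L(16)$ for $t<16$. For large $t$ this is a constant times a product of powers of $\log t$ and $\log\log t$. Finally put
$$\Psi(z)=\Gamma(d/2)\,(1-z)^{-d/2}\,\mathcal L(1/|1-z|).$$

\begin{lem}\label{transfer}
Let $g=\sum g_nz^n$ be analytic in $\Delta_r$, with $|g'|\le B|\Psi|$ there. Then $|g_n|\le C_rB\ga_n$ for $n\ge16$. If also $g'/\Psi\to c$ as $z\to1$ in $\Delta_r$, then $g_n/\ga_n\to c$.
\end{lem}

A Young tower is a factor of a tower with independent columns; see Korepanov \cite{Ko} and the coupling argument of \cite{KKM}. We recall the construction in the first paragraph of the next proof, and then move the cuts into $H$.

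\begin{lem}\label{regen}
On an extension of the probability space, $(\zeta_k)$ can be cut into finite strings, called cycles, so that it becomes a stationary regenerative sequence with i.i.d.\ cycles and the following holds. Let $L$ be the length of a cycle, and let $X$ and $X^*$ be the sums of $\k$ and $|\k|$ along it.

{\rm(i)} If a cycle begins at time $0$, then $(p,0)\in H$.

{\rm(ii)} The possible values of $(L,X)$ generate $\Z^{1+d}$.

{\rm(iii)} $E[\,r_0^L(1+X^*)^{4/3}]<\infty$ for some $r_0>1$.
\end{lem}

\begin{proof}
Choose $C_1$ with $C_0+\vartheta C_1<C_1$, and let $\mathcal D$ be the set of probability densities $\phi$ on $Y$ with $|\log\phi|_\vartheta\le C_1$. These lie between $e^{-C_1}$ and $e^{C_1}$. If $y$ has density $\phi\in\mathcal D$, then given $y\in j$ the point $Fy$ has a density $\phi_j$ proportional to $D_j\cdot\phi\circ F_j^{-1}$, so that $|\log\phi_j|_\vartheta\le C_0+\vartheta C_1$. Since
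$$|\log(\phi_j-\e)|_\vartheta\le|\log\phi_j|_\vartheta/(1-\e e^{C_1}),$$
there is a fixed $\e>0$ for which $\phi_j=\e+(1-\e)\phi_j'$ with $\phi'_j\in\mathcal D$. Now generate letters as follows, starting from $\phi=1$. Draw $j$ with probability $\int_j\phi\,dm_Y$. Then, with probability $\e$, end the current {\it word} and reset $\phi=1$; otherwise replace $\phi$ by $\phi'_j$. By induction, the letters have the law of the itinerary of an $m_Y$-distributed point. The words are i.i.d., and every finite word has positive probability. The number of letters in a word is geometric, and each conditional letter probability is at most $e^{C_1}m_Y(j)$. Hence the sum of $R$ over a word has an exponential moment.

Expand each letter $j$ into its $R(j)$ symbols, and pass to the stationary version of this regenerative sequence. Its symbols have the law of $(\zeta_k)$, because both laws are the almost sure limit of the empirical law of the shifts of the sequence just generated.

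By (T2), some string of symbols on an interval $[-k,k]$ has positive probability and forces $(p,0)\in H$. Fix a word $w$ containing this string, and one position of the string in it. Discard the old cuts, and cut instead at the centre of that string each time the word drawn is $w$. A new cycle consists of the last part of $w$, a geometric number of other words, and the first part of $w$. So the cycles are i.i.d., $L$ has an exponential moment, and (i) holds. The group in (ii) contains the length and displacement vector of $w$, hence that of every other word. Thus (ii) follows from (\ref{aper}).

Let $Z$ be the sum of $|\k|^{3/2}$ along a cycle. Then $EZ=EL\int|\k|^{3/2}d\bar\mu<\infty$ by (\ref{clt}), and $(X^*)^{4/3}\le L^{4/9}Z^{8/9}$. H\"older's inequality gives (iii).
\end{proof}

Put $m=EL$. Let $\omega_k$ record the cycle containing time $k$ and the position of $k$ in it. Let $\bP$ be the product of the law of $(\omega_k)$ and counting measure for the initial cell $\ell_0$, and let $\bE$ be its integral. Put $\xi_k=T^k(p,\ell_0)$, and let $\ell_k$ be the cell of $\xi_k$. Then $\xi_0$ has distribution $\mu$, and $\bP$ is invariant under the time shift $S$.

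The event that a cycle begins at time $k$ in the cell $x$ has $\bP$-measure $1/m$. Given this event, the cycles before and after $k$ are all independent, with the common cycle law. For $k=0$ we denote this conditional law by $P_x$.

Call a time $k$ {\it central} if a cycle begins at $k$ and $\ell_k=0$. By (i),
\begin{equation}\label{central}
\xi_k\in H\quad\mbox{at every central time $k$.}
\end{equation}

\subsection{The walk of the cycles}

Let $p_n(x)$ be the $P_0$-probability that a cycle begins at time $n$ in the cell $x$, and put
$$G_x(z)=\sum_{n\ge0}p_n(x)z^n,\qquad A_x=G_0-G_x.$$

\begin{lem}\label{fourier}
There are $\delta>0$ and $r>1$ such that
\begin{equation}\label{G}
G_x(z)=\frac1{(2\pi)^d}\int_{|\theta|<\delta}\frac{c(\theta)e^{-i\theta\cdot x}}{1-z\la(\theta)}\,d\theta+B_x(z),
\end{equation}
where the $B_x$ are analytic and uniformly bounded in $|z|<r$. Here $c(\theta)=1/m+O(|\theta|)$ and $c(-\theta)=\overline{c(\theta)}$. The function $\la$ is even, takes values in $(\frac12,1)$ for $0<|\theta|\le\delta$, and
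\begin{equation}\label{psi}
\psi(\theta):=1-\la(\theta)\sim\tfrac12(\theta\cdot\Sigma\theta)\,V(|\theta|^{-2})\qquad(\theta\to0).
\end{equation}
\end{lem}

\begin{proof}
We have $\sum_xG_x(z)e^{i\theta\cdot x}=1/(1-\Phi(z,\theta))$, where $\Phi=E[z^Le^{i\theta\cdot X}]$. By Lemma \ref{regen}(iii), $\Phi$ is analytic in $|z|<r_0$ and $C^1$ in $\theta$, and so is $\partial_z\Phi$. By (ii), the only zero of $1-\Phi$ with $|z|\le1$ and $\theta\in[-\pi,\pi]^d$ is $(1,0)$, and there $\partial_z\Phi=m$.

Choose $r_1\in(1,r_0)$ such that $1$ is the only zero of $1-\Phi(\cdot,0)$ in $|z|\le r_1$. For $|\theta|\le\delta$, with $\delta$ small, $1-\Phi(\cdot,\theta)$ has exactly one zero $1/\la(\theta)$ in this disc, and $\la$ is $C^1$. Put $c=\la/\partial_z\Phi(1/\la,\theta)$. Then $1/(1-\Phi)-c/(1-z\la)$ is analytic and uniformly bounded in the disc. For the remaining $\theta$, compactness shows that $1/(1-\Phi)$ is uniformly bounded in some disc $|z|<r$ with $1<r<r_1$. Fourier inversion gives (\ref{G}). Replacing $\theta$ by $-\theta$ conjugates both $c$ and $\la$.

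Decompose the stationary sequence at its first and last cuts in $(0,n]$. This gives
$$\sum_nz^n\int e^{i\theta\cdot\k_n}d\bar\mu=\Phi_0+\frac{\Phi_1\Phi_2}{1-\Phi}.$$
The $\Phi_j$ account for incomplete cycles. They are analytic in $|z|<r_0$ and continuous in $\theta$, with $\Phi_1(1,0)=1$ and $\Phi_2(1,0)=m$. Hence, uniformly for small $\theta$,
$$\int e^{i\theta\cdot\k_n}d\bar\mu=c_1(\theta)\la(\theta)^n+O(r_1^{-n}),$$
with $c_1$ continuous and $c_1(0)=1$. The left side is real, since $\k_n\circ\iota\circ\bar T^n=-\k_n$. So $\la(\theta)$, the limit of the ratio of consecutive terms, is real and therefore even.

By (\ref{clt}), $n\psi(\theta/b_n)\to\frac12\theta\cdot\Sigma\theta$ locally uniformly. Given a small $\theta$, take $n$ with $b_n\le1/|\theta|<b_{n+1}$ to obtain (\ref{psi}). Finally we decrease $\delta$, and then $r$, if necessary.
\end{proof}

Two consequences of (\ref{psi}) will be used for domination. For some $c_0>0$ and all large $N$,
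\begin{equation}\label{dom}
\psi(\theta)\ge c_0|\theta|^2,\qquad N\psi(\theta/b_N)\ge c_0|\theta|^{3/2}\quad(1\le|\theta|\le\delta b_N).
\end{equation}

\begin{lem}\label{sing}
For $r>1$ close enough to $1$, the $G_x$ extend analytically to $\Delta_r$, $|G_0|\ge1/4$ there, and the following holds. Limits are taken as $z\to1$ in $\Delta_r$.

{\rm(i)} $|G_0|\to\infty$, $\;G_0'/G_0^2\sim m\Psi$, and $|G_0'/G_0^2|\le C|\Psi|$.

{\rm(ii)} $|A_x|\le C\br x$ and $|A_x'/G_0|\le C\br x|\Psi|$. For fixed $x$, $A'_x/G_0=o(\Psi)$.

{\rm(iii)} $a(x):=m\lim A_x(z)$ exists, and $a(x)\sim a_\infty(x)$ as $|x|\to\infty$.
\end{lem}

\begin{proof}
Write $s=1-z$ and $N=1/|s|$. Since $1-z\la=\la s+\psi$ and $|\arg s|<3\pi/4$,
\begin{equation}\label{sector}
|1-z\la(\theta)|\ge C^{-1}(|s|+\psi(\theta)).
\end{equation}
So (\ref{G}) provides the extension. Substitute $\theta/b_N$ for $\theta$. By (\ref{psi})--(\ref{sector}) and dominated convergence, uniformly in $\arg s$,
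$$G_0'(z)\sim\frac{N^2}{m(2\pi b_N)^d}\int_{\R^d}\frac{d\theta}{(Ns+\frac12\theta\cdot\Sigma\theta)^2}.$$
For $d=1$ the same argument applies to $G_0$ itself. Evaluating the integrals, we get
\begin{align*}
G_0&\sim\frac1{m\sqrt{2\Sigma V(N)s}},&G_0'&\sim\frac{G_0}{2s}&&(d=1),\\
G_0&\sim\frac{W(N)}{2\pi m\sqrt{\det\Sigma}},&G_0'&\sim\frac1{2\pi m\sqrt{\det\Sigma}\;V(N)s}&&(d=2).
\end{align*}
For $d=2$ the first relation follows from the second: integrate along the real axis to $1-|s|$, and then along the circle of radius $|s|$ about $1$, which contributes $O(1)$.

In the unit disc $1-1/G_0$ generates a subprobability distribution, so $|G_0|\ge1/2$. As $|G_0|\to\infty$ at $1$, continuity gives $|G_0|\ge1/4$ in $\Delta_r$ after $r$ is decreased. Assertion (i) follows.

Since $\la$ is even,
$$A_x(z)=\frac1{(2\pi)^d}\int_{|\theta|<\delta}\frac{\sigma_x(\theta)}{1-z\la(\theta)}\,d\theta+B_0(z)-B_x(z),$$
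where $\sigma_x={\rm Re}\,c\cdot(1-\cos\theta\cdot x)-{\rm Im}\,c\cdot\sin\theta\cdot x$. As ${\rm Im}\,c=O(|\theta|)$, (\ref{dom}) gives $\int|\sigma_x|/\psi\le C\br x$. This proves the bound on $A_x$ and the existence of its limit.

If $d=2$, then $|\sigma_x|\le C|x||\theta|$ gives $|A_x'|\le C\br x|s|^{-1/2}$, which suffices for (ii). If $d=1$, then
$$|sA_x'|\le C\int\frac{|\sigma_x|}{\psi}\,\frac{|s|}{|s|+\psi}\,d\theta+C|s|.$$
This is at most $C\br x$ and tends to $0$. Since $1/|sG_0|\le C|\Psi|$, (ii) follows.

We have $a(x)=m(2\pi)^{-d}\int\sigma_x/\psi+O(1)$. The sine term contributes $O(\log|x|)$ for $d=1$ and $O(1)$ for $d=2$. The cosine term is non-negative near $0$, and its integral outside any fixed neighbourhood of $0$ is bounded. So we may substitute (\ref{psi}) in it, and
$$a(x)\sim\frac2{(2\pi)^d}\int_{|\theta|<\delta}\frac{1-\cos\theta\cdot x}{(\theta\cdot\Sigma\theta)V(|\theta|^{-2})}\,d\theta .$$
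For $d=1$, scaling by $|x|$ shows that this is asymptotic to $a_\infty(x)$. For $d=2$ use polar coordinates for $\Sigma^{1/2}\theta$. The angular mean of the cosine is a Bessel function, which tends to $0$ at infinity. So the right side is asymptotic to $(2\pi\sqrt{\det\Sigma})^{-1}\int_{16}^{|x|^2}dt/(tV(t))\sim a_\infty(x)$.
\end{proof}

Let $f_n(x)$ be the $P_x$-probability that $n$ is the first positive central time. Let $q_n(x,y)$ be the $P_x$-probability that a cycle begins at time $n$ in the cell $y$ and that $[0,n]$ contains no central time. Put
$$\mathcal K(x,y)=\begin{cases}a(-x)a(y)+xy/\Sigma^2&\mbox{for the tube with finite horizon},\\
a(-x)a(y)&\mbox{otherwise.}\end{cases}$$
The next result is the analogue of Kesten's theorem \cite{K} for steps of random duration.

\begin{prop}\label{walk}
For $n\ge16$,
$$f_n(x)\le C\br x\ga_n,\qquad q_n(x,y)\le C\br x\br y\ga_n.$$
As $n\to\infty$,
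$$\frac{f_n(0)}{\ga_n}\to m,\qquad\frac{f_n(x)}{\ga_n}\to a(-x)\quad(x\ne0),\qquad
\frac{m\,q_n(x,y)}{\ga_n}\to\mathcal K(x,y).$$
\end{prop}

\begin{proof}
The generating function of $f_n(x)$ is $1-1/G_0$ for $x=0$, and $G_{-x}/G_0=1-A_{-x}/G_0$ otherwise. Decomposition at the first central time gives
\begin{equation}\label{Qz}
\sum_nq_n(x,y)z^n=G_{y-x}-\frac{G_{-x}G_y}{G_0}
=(A_{-x}+A_y-A_{y-x})-\frac{A_{-x}A_y}{G_0}.
\end{equation}
Apply Lemmas \ref{transfer} and \ref{sing} to $-1/G_0$, $-A_{-x}/G_0$ and $-A_{-x}A_y/G_0$. This proves the assertions on $f_n$. It also shows that the last term of (\ref{Qz}), with its sign, has $n$-th coefficient $(a(-x)a(y)/m+o(1))\ga_n$, bounded in modulus by $C\br x\br y\ga_n$.

By (\ref{G}), the $n$-th coefficient of the bracket in (\ref{Qz}) is
$$\frac1{(2\pi)^d}\int_{|\theta|<\delta}c(\theta)\la(\theta)^n(1-e^{i\theta\cdot x})(1-e^{-i\theta\cdot y})\,d\theta,$$
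up to an error that is exponentially small uniformly in $x,y$. By (\ref{dom}) the integral is at most $C|x||y|b_n^{-d-2}$ in modulus. Now $b_n^{-d-2}=o(\ga_n)$, except for the tube with finite horizon. There $b_n^{-3}$ is a constant multiple of $\ga_n$, and the coefficient equals
$$\frac{xy}{2\pi m}\int_\R\theta^2e^{-n\Sigma\theta^2/2}d\theta+o(\ga_n)=\Big(\frac{xy}{m\Sigma^2}+o(1)\Big)\ga_n.\qedhere$$
\end{proof}

Letting $z\uparrow1$ in (\ref{Qz}), we find
$$Q(x,y):=\sum_nq_n(x,y)=\frac{a(-x)+a(y)-a(y-x)}m.$$
The Markov property gives $Q(x,y)\le Q(y,y)$, and the formula gives $Q(x,y)=Q(-y,-x)$. Also $Q\ge0$, so $a$ is subadditive. Therefore
\begin{equation}\label{green}
Q(x,y)\le Q(x,x)\wedge Q(y,y)\le C(\br x\wedge\br y),\qquad|a(x+y)-a(x)|\le C\br y.
\end{equation}
The cells in which the cycles begin form a random walk whose steps generate $\Z^d$. It is recurrent, since $G_0(1-)=\infty$. So $\bP$-almost everywhere there are infinitely many central times in both directions.

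\subsection{The two ends and proof of Proposition \ref{prop1}}

Let $\mathcal N_n$ be the event that $(0,n)$ contains no central time, and put
$$J_n(u,v)=\bE[\,u\cdot v\circ S^n;\,\mathcal N_n].$$
Let $e_0$ be the indicator that time $0$ is central. For $k\ge0$, let $\alpha_k$ be the first time $>k$, and $-\beta_k$ the last time $<-k$, at which a cycle begins. With $k$ understood, put
\begin{align*}
\pi_u(s,x)&=\bE[\,u;\ \alpha_k=s,\ \ell_s=x,\mbox{ no central time in }(0,s)],\\
\pi^*_v(t,y)&=\bE[\,v;\ \beta_k=t,\ \ell_{-t}=y,\mbox{ no central time in }(-t,0)].
\end{align*}

\begin{lem}\label{ends}
Let $u$ be a bounded function of $\ell_0$ and $(\omega_i)_{i\le k}$, and let $v$ be a bounded function of $\ell_0$ and $(\omega_i)_{i\ge-k}$. Suppose that both vanish for $|\ell_0|>\rho$. Then
\begin{equation}\label{Lam}
\La(u,v):=\lim_{n\to\infty}\frac{J_n(u,v)}{\ga_n}=\sum_{s,x,t,y}\pi_u(s,x)\,\mathcal K(x,y)\,\pi_v^*(t,y),
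\end{equation}
and, with norms taken in $L^4(\bP)$,
\begin{equation}\label{L4}
|\La(u,v)|\le C_\rho(k+1)^2\|u\|_4\|v\|_4.
\end{equation}
Moreover
\begin{equation}\label{e0}
\begin{gathered}
\La(u,e_0)=\sum_{s,x}\pi_u(s,x)a(-x),\qquad\La(e_0,v)=\sum_{t,y}\pi^*_v(t,y)a(y),\\
\La(e_0,e_0)=1.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
The distance $|\ell_{\alpha_k}-\ell_0|$ is at most the sum of $X^*$ over the cycles containing the times $0,\dots,k$. Each of these $k+1$ terms has the length-biased law, whose moment of order $4/3$ is finite by Lemma \ref{regen}(iii). H\"older's inequality gives
\begin{equation}\label{pi}
\sum_{s,x}|\pi_u(s,x)|\br x\le C_\rho(k+1)\|u\|_4,
\end{equation}
and similarly for $\pi_v^*$.

On $\{|\ell_0|\le\rho\}$ the variables $\alpha_k$ and $\beta_k$ have exponential tails. So, by the independence of the cycles, $J_n(u,v)$ differs by an exponentially small amount from
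\begin{equation}\label{dec}
m\sum_{s,t\le n/4}\sum_{x,y}\pi_u(s,x)\,q_{n-s-t}(x,y)\,\pi_v^*(t,y).
\end{equation}
Since $\ga_n$ is regularly varying, Proposition \ref{walk}, (\ref{pi}) and dominated convergence give (\ref{Lam}) and (\ref{L4}).

Up to errors of the same kind, $J_n(u,e_0)$ and $J_n(e_0,v)$ are
$$\sum_{s\le n/4}\sum_{x\ne0}\pi_u(s,x)f_{n-s}(x)\qquad\mbox{and}\qquad
\sum_{t\le n/4}\sum_{y\ne0}f_{n-t}(-y)\pi^*_v(t,y).$$
For the second sum, note that paths from $0$ to $y\neq0$ with no further central time have generating function $G_y/G_0$. Finally $J_n(e_0,e_0)=f_n(0)/m$. As $a(0)=0$, (\ref{e0}) follows.
\end{proof}

By (\ref{central}), $\varphi_H(\xi_0)\ge n$ implies $\mathcal N_n$. So Proposition \ref{prop1} is contained in the following statement, which is the form used later.

\begin{lem}\label{middle}
For each $\rho$, the quantity
$$\e_K=\limsup_{n\to\infty}\frac1{\ga_n}\,
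\bP\big[\mathcal N_n,\ |\ell_0|\vee|\ell_k|\vee|\ell_n|\le\rho\mbox{ for some }K<k<n-K\big]$$
tends to $0$ as $K\to\infty$.
\end{lem}

\begin{proof}
Let $\pi,\pi^*$ be the weights above for $u=v=1\{|\ell_0|\le\rho\}$, formed with $\alpha_0$ and $\beta_0$. At an exponentially small cost we may assume that all cycles meeting $[0,n]$ have length at most $n/8$.

Suppose first that $k$ is in the same cycle as $0$ or as $n-1$. Then $s>K$ or $t>K$ in (\ref{dec}). This case contributes at most
$$C\ga_n\Big(\sum_{s>K,\,x}\pi(s,x)\br x+\sum_{t>K,\,y}\pi^*(t,y)\br y\Big),$$
and the bracket tends to $0$.

For the other case put
$$\tau(l,x',y')=P_{x'}[\,L=l,\ \ell_l=y',\ |\ell_i|\le\rho\mbox{ for some }0\le i<l\,],$$
where $L$ is the length of the cycle beginning at time $0$. A given cycle meets $M(\rho)$ for at most $C_\rho L$ choices of the starting cell $x'$, and then $|x'|\vee|y'|\le\rho+X^*$. Hence
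\begin{equation}\label{tau}
\sum_{l,x',y'}\tau(l,x',y')(\br{x'}+\br{y'})\le C_\rho E[L(1+X^*)]<\infty.
\end{equation}
A union bound over the cycle containing $k$ shows that this case contributes at most
$$m\sum\pi(s,x)\,q_i(x,x')\,\tau(l,x',y')\,q_j(y',y)\,\pi^*(t,y).$$
The sum is over all cells and all times with
$$s+i+l+j+t=n,\qquad s,l,t\le n/8,\qquad s+i+l>K,\qquad l+j+t>K.$$

One of $i,j$ is at least $n/4$. If $j\ge n/4$, then $q_j(y',y)\le C\br{y'}\br y\ga_n$. Since $j$ is determined by the other indices, these terms sum to at most
$$C\ga_n\sum_{s,x}\sum_{l,x',y'}\pi(s,x)\,\tau(l,x',y')\br{y'}\sum_{i>K-s-l}q_i(x,x').$$
The innermost sum tends to $0$ as $K\to\infty$, and by (\ref{green}) it is at most $C\br x$. By (\ref{pi}), (\ref{tau}) and dominated convergence, the coefficient of $\ga_n$ tends to $0$. The terms with $i\ge n/4$ are treated in the same way, using $q_i(x,x')\le C\br x\br{x'}\ga_n$ and $Q(y',y)\le C\br y$.
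\end{proof}

\noindent{\sc Remark 2.}
Using the Green function on the shorter side avoids the product $\br{x'}\br{y'}$. This matters for infinite horizon, where $X^*$ is not square integrable.

\section{Proof of Theorem \ref{thm1}}

The hole is in general not a finite union of cylinders, so we first enlarge the class of observables. Call a function {\it $k$-local} if it depends only on $\ell_0$ and $(\omega_i)_{|i|\le k}$. Let $\mathcal C$ consist of the functions $u$ for which there are $\rho$ and uniformly bounded $k$-local functions $u_k,\bar u_k$ $(k\ge0)$, vanishing for $|\ell_0|>\rho$, such that
$$|u-u_k|\le\bar u_k\qquad\mbox{and}\qquad\bE\bar u_k\to0\mbox{ exponentially fast.}$$
This is a linear space, and $u\cdot v\circ S^j\in\mathcal C$ for $u,v\in\mathcal C$ and $j\in\Z$. If $f$ is regular, then $f(\xi_0)\in\mathcal C$ by (T2): take for $u_k$ a value of $f$ on the cylinder, and for $\bar u_k$ its oscillation there. We write simply $f$ for $f(\xi_0)$.

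\begin{prop}\label{class}
The limit $\La(u,v)=\lim J_n(u,v)/\ga_n$ exists for all $u,v\in\mathcal C$ and equals $\lim_k\La(u_k,v_k)$. The bilinear form $\La$ has rank at most two for the tube with finite horizon, and at most one otherwise.
\end{prop}

\begin{proof}
With $\chi=1\{|\ell_0|\le\rho\}$,
$$|J_n(u,v)-J_n(u_k,v_k)|\le CJ_n(\bar u_k,\chi)+CJ_n(\chi,\bar v_k).$$
Divide by $\ga_n$ and let $n\to\infty$. By (\ref{L4}) the limit of the right side is at most $C(k+1)^2(\|\bar u_k\|_4+\|\bar v_k\|_4)$, which tends to $0$. This proves the first assertion. The bound on the rank holds for $k$-local functions by (\ref{Lam}). It passes to the limit because it is expressed by the vanishing of determinants.
\end{proof}

From now on let $\rho$ be so large that $H\subset M(\rho)$, and put
$$h_K=1\{\xi_1,\dots,\xi_K\notin H\},\qquad h_K^*=1\{\xi_{-1},\dots,\xi_{-K}\notin H\}.$$
The next proposition explains why the first return law does not depend on $H$.

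\begin{prop}\label{exit}
For $u\in\mathcal C$, as $K\to\infty$
$$\La(1_Hh_K,u)\to\La(e_0,u)\qquad\mbox{and}\qquad\La(u,1_Hh_K^*)\to\La(u,e_0).$$
\end{prop}

\begin{proof}
By linearity we may suppose that $0\le u\le1\{|\ell_0|\le\rho\}$, increasing $\rho$ if necessary. Let $e_s$ be the indicator that $-s$ is the last central time $\le0$. Let $\mathcal E_s$ be the event that $\xi_s\in H$ and $\xi_{s+1},\dots,\xi_{s+K}\notin H$. By shift invariance,
$$J_{n-s}(e_s1_Hh_K,u)=\bE[\,e_0\cdot u\circ S^n;\ \mathcal N_n\cap\mathcal E_s].$$

Fix $A\le K$. The events $\mathcal E_0,\dots,\mathcal E_A$ are disjoint. If time $0$ is central, then by (\ref{central}) one of them occurs, unless $\xi_k\in H$ for some $A<k\le A+K$. Lemma \ref{middle} therefore gives
$$0\le\La(e_0,u)-\sum_{s\le A}\La(e_s1_Hh_K,u)\le\e_A.$$
On the other hand, positivity and (\ref{L4}) with $k=0$ give
\begin{align*}
0&\le\La(1_Hh_K,u)-\sum_{s\le A}\La(e_s1_Hh_K,u)\\
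&\le C\,\bP\big[\,|\ell_0|\le\rho,\mbox{ no central time in }[-A,0]\,\big]^{1/4}.
\end{align*}
By recurrence the last bound tends to $0$ as $A\to\infty$. Letting $K\to\infty$ and then $A\to\infty$ proves the first relation. The second is proved in the same way, using the first central time $\ge0$; both estimates are symmetric in the direction of time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\it Convergence and factorization.} Let $f,g$ be regular and supported in $M(\rho)$. By (\ref{central}) and Lemma \ref{middle},
$$\limsup_{n\to\infty}\frac1{\ga_n}\big|C^n_H(f,g)-J_n(fh_K,gh^*_{K'})\big|\le\|f\|_\infty\|g\|_\infty\,\e_{K\wedge K'}.$$
By Proposition \ref{class}, both limits in
\begin{equation}\label{LH}
\La_H(f,g):=\lim_{n\to\infty}\frac{C_H^n(f,g)}{\ga_n}=\lim_{K,K'\to\infty}\La(fh_K,gh^*_{K'})
\end{equation}
exist and are equal, and $\La_H$ obeys the same bound on its rank as $\La$.

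Define the positive functional $\nu_H(f)=\La_H(f,1_H)$. Time reversal gives $C^n_H(f,g)=C^n_{\check H}(\check g,\check f)$, so $\La_H(1_H,g)=\nu_{\check H}(\check g)$. From (\ref{LH}) and Proposition \ref{exit},
\begin{equation}\label{nu}
\nu_H(f)=\lim_K\La(fh_K,e_0),\qquad\nu_{\check H}(\check g)=\lim_K\La(e_0,gh_K^*).
\end{equation}
One more application of Proposition \ref{exit} yields $\nu_H(1_H)=\La(e_0,e_0)=1$. Thus $\La_H(1_H,1_H)=1$, and the Schur complement
$$\La'_H(f,g)=\La_H(f,g)-\La_H(f,1_H)\La_H(1_H,g)$$
has rank one less than $\La_H$. Except for the tube with finite horizon it vanishes, and (\ref{main}) holds with $\nu'_H=0$.

\vskip2mm
{\it Growth of $\nu_H$.} Fix $\rho$ with $H\subset M(\rho)$. By (\ref{e0}) with $k=0$ and (\ref{green}),
\begin{equation}\label{cell}
\La(\one_\ell,e_0)=a(-\ell)+O(1),\qquad\La(e_0,\one_\ell)=a(\ell)+O(1).
\end{equation}
A path counted in $J_n(\one_\ell(1-h_K),e_0)$ has a cycle that meets $M(\rho)$ and ends at a time in $[\alpha_0,\alpha_K]$. At an exponentially small cost we may suppose that $\alpha_K\le n/2$. If the next cycle begins in the cell $y'$, the rest of the path has probability at most $C\br{y'}\ga_n$ by Proposition \ref{walk}.

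When the cycle in question contains time $0$, we have $|y'|\le\rho+X^*$, so its contribution is at most $C\ga_n$. Summing over the later cycles, we obtain
$$\La(\one_\ell(1-h_K),e_0)\le C+C\sum_{l,x',y'}\bE[\one_\ell\,Q(\ell_{\alpha_0},x')]\,\tau(l,x',y')\br{y'},$$
with $C$ independent of $K$ and $\ell$. By (\ref{green}) and Lemma \ref{sing}(iii), for large $|\ell|$ the expectation is at most $C(\br{x'}\wedge a_\infty(\ell))$. By (\ref{tau}) and dominated convergence, the right side is $o(a_\infty(\ell))$. Together with (\ref{nu}) and (\ref{cell}), this proves (\ref{growth}).

\vskip2mm
{\it The tube with finite horizon.} Here $a(x)\sim|x|/\Sigma$. The kernel $\mathcal K$ is non-negative by Proposition \ref{walk}. Dividing $\mathcal K(x,y)$ by $|x|$ and letting $x\to\pm\infty$, we get $a(y)\ge|y|/\Sigma$. So $\mathcal K(x,y)\le2a(-x)a(y)$. By Lemma \ref{ends} and Proposition \ref{class},
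$$\La(u,v)\le2\La(u,e_0)\La(e_0,v)\qquad\mbox{for non-negative }u,v\in\mathcal C.$$
Using (\ref{LH}), (\ref{nu}) and (\ref{cell}), and (\ref{growth}) for both $H$ and $\check H$, we deduce that as $|\ell|\wedge|\ell'|\to\infty$
\begin{align*}
0\le\La(\one_\ell,\one_{\ell'})-\La_H(\one_\ell,\one_{\ell'})
&\le2\big[\La(\one_\ell,e_0)-\nu_H(\one_\ell)\big]\La(e_0,\one_{\ell'})\\
&\quad+2\La(\one_\ell,e_0)\big[\La(e_0,\one_{\ell'})-\nu_{\check H}(\one_{\ell'})\big]\\
&=o(|\ell\ell'|).
\end{align*}
By (\ref{Lam}), $\La(\one_\ell,\one_{\ell'})=(|\ell\ell'|+\ell\ell')/\Sigma^2+o(|\ell\ell'|)$. Hence $\La'_H(\one_\ell,\one_{\ell'})\sim\ell\ell'/\Sigma^2$.

Since $\La'_H$ has rank at most one, it follows that it has a unique factorization $\La'_H(f,g)=\nu'_H(f)\nu''_H(g)$ with $\nu'_H(\one_\ell)\sim\nu''_H(\one_\ell)\sim\ell/\Sigma$. This uniqueness and time reversal give $\nu''_H(g)=\nu'_{\check H}(\check g)$. Finally $\La'_H(1_H,\cdot)=0$, so $\nu'_H(1_H)=0$. This completes the proof.
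\end{proof}

\end{document}
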